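\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathscr L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fK}{\mathfrak K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{The generalised PAM and KPZ equations in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

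\begin{abstract}
We solve the generalised parabolic Anderson model equation
$$(\partial_t-\Delta)u=f(u)\zeta$$
and the generalised KPZ equation
$$(\partial_t-\Delta)u=f(u)\zeta+g(u)|\nabla u|^2$$
for all times on the whole space $\R^d$, in the full subcritical regime, for $f,g\in C_b^\infty$. Every enhanced noise of subpolynomial growth has a smallest and a largest global solution. They coincide if the valleys of a primitive of $g$ have at most logarithmic depth, and a counterexample shows that the logarithm is optimal. No condition on $g$ is needed when the noise is white in time. In particular, the first equation is globally well-posed on $\R^3$ with space white noise, and the second on $\R$ with space-time white noise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Singular PDEs in infinite volume}

Regularity structures \cite{H} and paracontrolled calculus \cite{GIP} give a pathwise meaning to the generalised KPZ equation (gKPZ)
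\begin{equation}\label{EqMain}
\LL u:=(\partial_t-\Delta)u=f(u)\zeta+g(u)|\nabla u|^2,
\end{equation}
and to the generalised parabolic Anderson model (gPAM), which is the case $g=0$. The noise $\zeta$ has parabolic regularity $\alpha-2$, and the equation is subcritical when $\alpha>0$. Using their high order paracontrolled calculus, Bailleul and Bernicot \cite{BB} proved that (gPAM) on a closed $3$-manifold and (gKPZ) on the circle are well-posed for $2/5<\alpha<1/2$. This range covers white noise in both cases. Unless the equation is linear, their solutions are local in time.

The present work constructs solutions for all times, on the whole space, and for all $\alpha\in(0,1)$. There are two obstacles.
\begin{itemize}
\item[\textsf{(a)}] The equation has no damping, and the fixed point estimates are superlinear in the unknown. An \emph{a priori bound} is needed, and it has to be local in space.
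\item[\textsf{(b)}] A stationary noise is unbounded on $\R^d$. Perturbations travel faster where the noise is large, and \emph{uniqueness} fails if they can arrive from infinity in finite time.
\end{itemize}
We shall see that the first obstacle can always be overcome, and that the second is sometimes real.

\subsection{Overview}

The local theory now covers the full subcritical regime, both with regularity structures \cite{BHZ,CH,BCCH,HS} and with paracontrolled calculus \cite{BM,BrM}. The two languages are related in \cite{BH}. We use modelled distributions, since our arguments are pointwise.

On the torus, global solutions of (gPAM) were obtained for $\alpha$ close to $1$ by Chandra, de Lima Feltes and Weber \cite{CFW} and by Shen, Zhu and Zhu \cite{SZZ1}. Esquivel and Schwarzfischer \cite{ES} reached all $\alpha>0$ by comparing the solution with solutions started from constants. Sauer and Steele \cite{SS} extended this to (gKPZ) on the circle, with lower order terms, for symmetric models.

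Less is known in infinite volume. Hairer and Labb\'e \cite{HL} solved the linear equation with white noise on $\R^3$ and on the line. The KPZ equation on the line and some of its Hamilton--Jacobi--Bellman variants are treated in \cite{PR,ZZZ}. The closest result to ours is that of Shen, Zhu and Zhu \cite{SZZ2}, who prove global well-posedness of (gPAM) on $\R^2$ for $\alpha>3-\sqrt5\approx0.76$, under a weaker smoothness assumption on $f$ than ours. To our knowledge, the nonlinear equations of \cite{BB} had no global pathwise theory on the whole space.

Our construction has three steps.
\begin{enumerate}
\item[\textbf{1.}] \textbf{Comparison.} \emph{Two solutions that touch have the same local expansion at the point of contact. This gives a comparison principle on bounded domains for an arbitrary model. It controls oscillations through a version of the barrier argument of \cite{ES}.}
\item[\textbf{2.}] \textbf{Interior estimate.} \emph{A bound on the oscillation in a cylinder controls the whole expansion in a smaller cylinder, at an explicit scale.}
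\item[\textbf{3.}] \textbf{Extremal solutions.} \emph{We switch off the noise outside a large ball, and raise or lower the initial condition near its boundary. The resulting solutions converge monotonically as the ball grows, and the scale found in step 2 controls the gap between the two limits.}
\end{enumerate}

\subsection{The mechanics of propagation from infinity}

The role of $g$ can be seen on the noiseless equation. Let $G'=g$ and $\Phi'=e^G$. Then $w=\Phi(u)$ solves the heat equation, and $\nabla u=e^{-G(u)}\nabla w$. So $u$ becomes steep where it crosses a value at which $G$ is much smaller than on both sides. We measure this by the \textbf{valley depth}
\begin{equation}\label{EqDepth}
D(M):=\sup_{b\in\R}\Big(\min\Big\{\max_{[b-M,b]}G\,,\ \max_{[b,b+M]}G\Big\}-G(b)\Big).
\end{equation}
One always has $0\le D(M)\le\|g\|_\infty M$. The function $D$ is bounded if $G$ is the sum of a monotone function and a bounded function. This is the case if $g$ has a constant sign or is periodic.

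Here is an informal account of the uniqueness proof. On a ball of radius $L$, the size $\lambda$ of the enhanced noise and the local oscillation $M$ of a solution grow more slowly than any power of $L$. The solution is regular at a scale $r$ which is a negative power of $\lambda Me^{D(M)}$. In a norm with weight $e^{-|x|}$, the difference of two solutions grows by at most a constant factor in each time step of length $r^2$. The influence of the boundary on the origin is thus at most $\exp(CTr^{-2}-cL)$, which tends to $0$ provided
$$D(M)=o(\log L).$$
This holds if $D$ grows at most logarithmically. It holds for every $g$ if $M=o(\log L)$, and independence in time gives exactly that.

\subsection{Setting and results}

Fix $d\ge1$, functions $f,g\in C_b^\infty(\R)$, and $\alpha\in(0,1)$. Since $\alpha$ may be decreased, we take it irrational. For $z=(t,x)$ set
$$|z|:=\max(|t|^{1/2},|x|),\qquad Q_r(z):=(t-r^2,t]\times B_r(x),\qquad\langle x\rangle:=(1+|x|^2)^{1/2},$$
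and write $B_r$ for $B_r(0)$. We denote by $L^{o(1)}$ any quantity that is $O(L^\eps)$ for all $\eps>0$.

The enhanced noise is an admissible model $Z=(\Pi,\Gamma)$ on the usual regularity structure of \eqref{EqMain}. This structure and the results that we quote are recalled in Appendix \ref{Appendix}. We write $\|Z\|_z$ for the norm of $Z$ on the parabolic ball of radius $20$ about $z$. We fix a small $\kappa>0$ and set $\gamma:=2-\alpha+\kappa\in(1,2)$.

We shall also need the equation
$$\LL u=\chi(x)f(u)\zeta+g(u)|\nabla u|^2+\sigma,$$
with a smooth \emph{cutoff} $\chi$ and a constant \emph{drift} $\sigma$. Its right hand side is represented by
$$F(U):=\cQ_{<\kappa}\big(\chi f(U)\Xi+g(U)|\partial U|^2\big)+\sigma\one.$$
When they are not mentioned, $\chi=1$ and $\sigma=0$.

\begin{defn}\label{DefSolution}
A \textbf{solution} on an open set $O$ is a modelled distribution $U$, locally in $\cD^\gamma$ on $O$, such that
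\begin{equation}\label{EqSolution}
U=u\one+u'\cdot X+\cQ_{<\gamma}\cI F(U),\qquad\LL u=\cR F(U),
\end{equation}
for some functions $u,u'$. A \textbf{global solution} with initial condition $u_0$ is a solution on $(0,\infty)\times\R^d$ such that $u$ extends continuously to $t=0$ with value $u_0$, and $\sup_{t\le T}|u(t,x)|=O(\langle x\rangle^2)$ for every $T$.
\end{defn}

The usual fixed points of \cite{H} satisfy \eqref{EqSolution}. By Lemma \ref{LemContact} below, $u$ determines $U$, so we also call $u$ a solution. Fix $\eta\in(0,\alpha/2)$, as small as desired.

\begin{defn}\label{DefTempered}
The model $Z$ and the function $u_0$ are \textbf{tempered} if, for every $T$,
\begin{equation}\label{EqTempered}
\sup_{z\in[0,T]\times B_L}\|Z\|_z=L^{o(1)},\qquad
\sup_{x,y\in B_L,\ 0<|x-y|\le1}\frac{|u_0(x)-u_0(y)|}{|x-y|^\eta}=L^{o(1)}.
\end{equation}
\end{defn}

Only increments of $u_0$ appear here, so linear growth is allowed.

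\begin{thm}[Pathwise theory]\label{ThmMain}
Let $Z$ and $u_0$ be tempered.
\begin{itemize}
\item[(i)] There are global solutions $u^-\le u^+$ such that every global solution lies between them. They satisfy $\sup_{[0,T]\times B_L}|u^\pm-u_0|=L^{o(1)}$ for every $T$.
\item[(ii)] One has $u^-=u^+$ if
\begin{equation}\label{EqShallow}
D(M)=O(\log M)\qquad\text{as }M\to\infty,
\end{equation}
and in particular for \emph{(gPAM)}. One also has $u^-=u^+$, for every $g$, if the quantities in \eqref{EqTempered} are bounded in $L$, as they are in the periodic case.
\item[(iii)] Assume $u^-=u^+=u$. Let $Z_n\to Z$ as models and $u_{0,n}\to u_0$ uniformly, on every compact set, with \eqref{EqTempered} holding uniformly in $n$. Then $u_n^\pm\to u$ locally uniformly on $[0,\infty)\times\R^d$.
\end{itemize}
\end{thm}

It is natural to expect uniqueness for every $g$. This is false, and the logarithm in \eqref{EqShallow} cannot be improved.

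\begin{thm}[Optimality]\label{ThmCounter}
Let $d=1$, $f=1$ and $\alpha\in(2/3,1)$. Assume that $ug(u)\ge0$ for all $u$, and that $D(M)/\log M\to\infty$, as for $g=\tanh$. Then there are a smooth periodic $u_0$, and a smooth $\zeta$ whose canonical model is tempered, for which $u^-\ne u^+$.
\end{thm}

Randomness in time restores uniqueness. Let $\zeta$ be a stationary random distribution, $\zeta_\eps$ its convolution with a compactly supported mollifier at scale $\eps$, and $Z_\eps$ the BPHZ model of $\zeta_\eps$. Call $\zeta$ \emph{renormalisable} if $Z_\eps$ converges to a model $Z$, on every compact set, in $L^k(\mathbb P)$ for all $k<\infty$. By \cite{CH,HS}, this holds for space-time white noise with $d=1$ and space white noise with $d=3$, for $\alpha<1/2$ close to $1/2$. It also holds for rougher Gaussian noises under the power counting conditions of these works. The equation associated with $Z_\eps$ is
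\begin{equation}\label{EqRenormalised}
\LL u_\eps=f(u_\eps)\zeta_\eps+g(u_\eps)|\nabla u_\eps|^2+\sum_\tau c_\eps(\tau)\Upsilon_\tau(u_\eps,\nabla u_\eps),
\end{equation}
with the deterministic counterterms of \cite{BCCH}.

Call $\zeta$ \emph{white in time} if its restrictions to time intervals at positive distance from each other are mutually independent. For such noises we ask that for every $\eps>0$ there be a constant $K_\eps$ with
\begin{equation}\label{EqData}
|u_0(x)-u_0(y)|\le K_\eps(1+|x-y|)+\eps\log L,\qquad x,y\in\overline B_L,\quad L\ge1.
\end{equation}
Uniformly H\"older functions are tempered and satisfy \eqref{EqData}. The same is true of almost every two-sided Brownian path, by the identity $\mathbb P(\sup_{y\ge0}(W_y-Ky)>a)=e^{-2Ka}$ and the Borel--Cantelli lemma.

\begin{thm}[Random noise]\label{ThmRandom}
Let $\zeta$ be renormalisable, and let $u_0$ be deterministic and tempered. Assume either that \eqref{EqShallow} holds, or that $\zeta$ is white in time and \eqref{EqData} holds. Then there is almost surely a unique global solution $u$. Equation \eqref{EqRenormalised} has global classical solutions started from $u_0$ with at most quadratic growth, and any choice of them converges to $u$, locally uniformly in probability.
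\end{thm}

\begin{cor}
For all $f,g\in C_b^\infty$ and all uniformly H\"older initial conditions, \emph{(gPAM)} on $\R^3$ with space white noise and \emph{(gKPZ)} on $\R$ with space-time white noise are globally well-posed.
\end{cor}

We work in flat space only, so the curved geometries of \cite{BB} are not covered. The noise in Theorem \ref{ThmCounter} is deterministic. We do not decide almost sure uniqueness when \eqref{EqShallow} fails and the noise is correlated in time.

Section \ref{SecComparison} proves the comparison principle. Section \ref{SecToolkit} contains the short time theory and the interior estimate. Theorems \ref{ThmMain} and \ref{ThmRandom} are proved in Section \ref{SecGlobal}, and Theorem \ref{ThmCounter} in Section \ref{SecCounter}.

\section{Comparison principle}\label{SecComparison}

When two classical solutions first touch, they have the same value and the same gradient, hence the same nonlinearity. This is the starting point of the theory of viscosity solutions \cite{CIL}. The works \cite{ES,SS} use comparison for the regularised equations. We show that it holds directly for any model.

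\begin{lem}\label{LemContact}
Let $U,V$ be solutions near $z=(t,x)$, with the same cutoff and arbitrary drifts. If $u(t,\cdot)\le v(t,\cdot)$ near $x$, with equality at $x$, then $U(z)=V(z)$.
\end{lem}

\begin{proof}
Suppose not, and let $\beta>0$ be the lowest degree present in $U(z)-V(z)$. At the point $z$, the three terms
$$\chi\big(f(U)-f(V)\big)\Xi,\qquad\big(g(U)-g(V)\big)|\partial U|^2,\qquad g(V)\,\partial(U-V)\cdot\partial(U+V)$$
contain only symbols of degree at least $\beta+\alpha-2$. As $\cI\one=0$, all symbols in $\cI F(U)-\cI F(V)$ have degree larger than $\beta$. By \eqref{EqSolution}, we must have $\beta=1$ and $u'(z)\ne v'(z)$. Since $\gamma>1$, it follows that
$$(u-v)(t,y)=(u'-v')(z)\cdot(y-x)+o(|y-x|).$$
This function changes sign near $x$, a contradiction.
\end{proof}

The same count of degrees, with $u\one+u'\cdot X$ in place of $V$, shows that a solution takes polynomial values outside the support of $\chi$.

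\begin{thm}[Comparison]\label{ThmComparison}
Let $B$ be a ball. Let $u,v$ be solutions on $(s,T)\times B$ with the same cutoff and drifts $\sigma<\sigma'$. Assume that they are continuous on $[s,T)\times\overline B$, and that $u<v$ on $\{s\}\times\overline B$ and on $[s,T)\times\partial B$. Then $u<v$ on $[s,T)\times\overline B$.
\end{thm}

\begin{proof}
Otherwise there is a first point of contact. It is interior, and we move it to the origin. Then $w:=u-v$ is nonpositive for $t\le0$, and $w(0)=0$. By Lemma \ref{LemContact},
$$\LL w=\cR H-(\sigma'-\sigma),\qquad\text{with }H\in\cD^\kappa\text{ and }H(0)=0.$$
Let $\mathsf p_t$ be the heat kernel. Let $\theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta\ge0$ be a smooth spatial cutoff with small support, equal to $1$ near $0$. For small $r$ set
$$k(t,x):=\one_{t<0}\,\mathsf p_{-t}(x)\,\theta(-t/r^2)\,\vartheta(x).$$
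Write $k=\sum_nk_n$ with a smooth partition of unity on the annuli $|z|\simeq2^{-n}$. Each $k_n$ is $2^{-2n}\min(1,(2^nr)^3)$ times a test function at scale $2^{-n}$, taken from a bounded family. Since $H(0)=0$, the reconstruction bound \eqref{EqReconstruction} gives $\sum_n|\langle\cR H,k_n\rangle|\lesssim r^{2+\kappa}$. Also $\int k\ge r^2/2$. Hence
\begin{equation}\label{EqMeanValue}
\sum_n\langle\LL w,k_n\rangle\le Cr^{2+\kappa}-(\sigma'-\sigma)r^2/2.
\end{equation}
Now integrate by parts in the partial sums. The terms coming from the truncation at scale $2^{-n}$ are bounded by a multiple of $\sup_{|z|\lesssim2^{-n}}|w|$, which tends to $0$. The terms containing derivatives of $\vartheta$ are $O(r^3)$, by Gaussian decay. So the left hand side of \eqref{EqMeanValue} equals
$$\int r^{-2}\theta'(-t/r^2)\,\mathsf p_{-t}(x)\,\vartheta(x)\,w(t,x)\,dt\,dx+O(r^3).$$
The integral is nonnegative, since $\theta'\le0$ and $w\le0$. This contradicts \eqref{EqMeanValue} for small $r$.
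\end{proof}

\begin{rem}\label{RemClassical}
For the canonical or BPHZ model of a smooth noise, solutions are classical solutions of an equation $\LL u=\mathsf F(z,u,\nabla u)+\sigma$; see Appendix \ref{AppSmooth}. Theorem \ref{ThmComparison} then holds for all classical solutions of this equation, because $\LL(u-v)\ge0$ at a first point of contact.
\end{rem}

\section{A toolkit for a priori estimates}\label{SecToolkit}

In this section we fix a time $T$, a compactly supported cutoff $\chi$, and a number $\lambda\ge1$ such that
$$\|Z\|_z\le\lambda\qquad\text{for }z\in[0,T]\times\supp\chi.$$
Drifts lie in $[-1,1]$. Constants depend only on $d,\alpha,\kappa,\eta,f,g$ and a bound on $\|\chi\|_{C^2}$.

We first normalise the model. Let $\mathsf d_\lambda$ multiply each symbol containing $n$ noises by $\lambda^n$. We replace $(\Pi,\Gamma,U)$ by $(\Pi\mathsf d_\lambda^{-1},\mathsf d_\lambda\Gamma\mathsf d_\lambda^{-1},\mathsf d_\lambda U)$. This preserves admissibility, leaves $u$ unchanged, and replaces $f$ by $\lambda f$ in $F$. The operators $\Gamma_{zz'}$ do not increase the number of noises, and the coefficients that preserve it are universal polynomials in $z-z'$. So the new model has norm $O(1)$ on $[0,T]\times\supp\chi$. All modelled distributions below take polynomial values outside $\supp\chi$, so the size of the model elsewhere plays no role.

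\subsection{Short time solutions}

Fix $s\in[0,T]$ and $\rho\in(0,1]$, and set $\ell_z:=\sqrt{t-s}$. For $\fK\subset(s,s+\rho^2]\times\R^d$, the weighted norms of \cite{H} are
$$\|H\|_{a,b;\fK}:=\sup_{z,\beta}\ell_z^{(\beta-b)\vee0}|H(z)|_\beta+\sup_{z,z',\beta}(\ell_z\wedge\ell_{z'})^{a-b}\,\frac{|H(z)-\Gamma_{zz'}H(z')|_\beta}{|z-z'|^{a-\beta}},$$
where $\beta<a$, and $z,z'\in\fK$ satisfy $0<|z-z'|\le\ell_z\wedge\ell_{z'}$. A prime means that $\beta=0$ is omitted from the first supremum. We use the dimensionless quantities
$$\|U\|'_\fK:=\rho^\eta\|U\|'_{\gamma,\eta;\fK},\qquad\|U\|_\fK:=\sup_\fK|u|+\|U\|'_\fK,\qquad\|H\|^-_\fK:=\rho^{2\eta}\|H\|_{\kappa,2\eta-2;\fK}.$$
The subscript $x$ stands for $\fK=(s,s+\rho^2]\times B_2(x)$. The next statement is derived from the estimates of \cite{H} in Appendix \ref{AppEstimates}. There $\cP$ is the lift of the inverse of $\LL$ with zero initial condition at time $s$.

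\begin{prop}\label{PropEstimates}
Let $\fK=(s,s+\rho^2]\times B$, for a ball $B$ of radius at most $2$.
\begin{itemize}
\item[(i)] If $z,z'\in\fK$ and $|z-z'|\le\rho$, then $|u(z)-u(z')|\lesssim\|U\|'_\fK\,(|z-z'|/\rho)^\eta$.
\item[(ii)] If $\|U\|'_\fK,\|V\|'_\fK\le m\le1$, then
$$\|F(U)\|^-_\fK\lesssim\lambda\rho^\alpha+m^2,\qquad\|F(U)-F(V)\|^-_\fK\lesssim(\lambda\rho^\alpha+m)\|U-V\|_\fK.$$
\item[(iii)] One has $\|\cP H\|_x\lesssim\sup_ye^{-2|x-y|}\|H\|^-_y$.
\end{itemize}
\end{prop}

For a function $v$ on $\R^d$, set
$$[v]_{\rho,x}:=\sup_{0<|y-x|\le\rho}\rho^\eta\frac{|v(x)-v(y)|}{|x-y|^\eta},\quad[v]_\rho:=\sup_x[v]_{\rho,x},\quad\|v\|_{*,\rho}:=\sup_xe^{-|x|}\big(|v(x)|+[v]_{\rho,x}\big).$$
Exponential weights are used for the same purpose in \cite{HL,SZZ2}.

\begin{prop}\label{PropLocal}
There is $\delta_0\in(0,1)$ with the following property. If $[v]_\rho\le2\delta_0$ and $\lambda\rho^\alpha\le\delta_0^2$, there is a solution $u$ on $(s,s+\rho^2)\times\R^d$, continuous on the closed strip, with $u(s)=v$ and
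\begin{equation}\label{EqLocalHolder}
|u(z)-u(z')|\le(|z-z'|/\rho)^\eta\qquad\text{for }|z-z'|\le\rho.
\end{equation}
Two such solutions, with data $(v,\sigma)$ and $(\bar v,\bar\sigma)$, satisfy
\begin{equation}\label{EqLocalStability}
\|u(t)-\bar u(t)\|_{*,\rho}\le C\big(\|v-\bar v\|_{*,\rho}+|\sigma-\bar\sigma|\big),\qquad s\le t\le s+\rho^2.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal Gv$ be the first order Taylor jet of $P_{t-s}v$, where $P$ is the heat semigroup. We have $|v(x)-v(y)|\le2[v]_\rho|x-y|/\rho$ for $|x-y|\ge\rho$. The Gaussian bounds on derivatives of the heat kernel therefore give $\|\mathcal Gv\|'_x\lesssim[v]_\rho$, and likewise $\|\mathcal Gv\|_x\lesssim e^{|x|}\|v\|_{*,\rho}$.

Consider the map $W\mapsto\cP F(\mathcal Gv+W)$ on the set of those $W$ that are polynomial outside $\supp\chi$ and satisfy $\sup_x\|W\|_x\le\delta_0$. By Proposition \ref{PropEstimates}, its values have norm at most $C\delta_0^2$, and its Lipschitz constant is at most $C\delta_0$. For small $\delta_0$ it has a fixed point. Then $U=\mathcal Gv+W$ is a solution with $\|U\|'_x\lesssim\delta_0$, which gives \eqref{EqLocalHolder}.

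For two sets of data, $E:=\sup_xe^{-|x|}\|U-\bar U\|_x$ is finite, and the same estimates give
$$E\le C\big(\|v-\bar v\|_{*,\rho}+|\sigma-\bar\sigma|+\delta_0E\big).$$
We absorb the last term and apply Proposition \ref{PropEstimates}(i) to $U-\bar U$.
\end{proof}

\subsection{The noiseless equation}

For $M\ge1$, set
$$\Lambda(M):=M^2e^{D(M)}.$$

\begin{lem}\label{LemGradient}
Let $v$ be smooth on $Q_1(0)$, with $\osc v\le M$ and $\big|\LL v-g(v)|\nabla v|^2\big|\le1$. Then $|\nabla v(0)|\lesssim\Lambda(M)$.
\end{lem}

\begin{proof}
Let $b=v(0)$, and normalise $G$ by $G(b)=0$. By \eqref{EqDepth}, $G\le D(M)$ on $[b-M,b]$ or on $[b,b+M]$. By symmetry we assume the former, and set
$$w:=\int_{b-M-1}^ve^{G(a)}da.$$
As $g$ is bounded and $v\ge b-M$, we have $w\gtrsim e^{G(v)}$. Hence
$$|\LL w|\le Cw,\qquad0<w\le e^{CM},\qquad w(0)\le CMe^{D(M)},\qquad\nabla w(0)=\nabla v(0).$$
Let $\vartheta\ge0$ be a smooth cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. Duhamel's formula gives
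$$w(0,x)=P_\tau\big(\vartheta w(-\tau)\big)(x)+\int_0^\tau P_t\big(\vartheta\LL w(-t)\big)(x)\,dt+e_\tau(x),\qquad|x|<1/4,$$
where $e_\tau$ collects the terms with derivatives of $\vartheta$. After an integration by parts, $|e_\tau(0)|+|\nabla e_\tau(0)|\lesssim e^{-c/\tau}\sup w$. This is $O(1)$ for $\tau\le\tau_0:=c'/M$, with $c'$ small.

The function $m(t):=P_t(\vartheta w(-t))(0)$ thus satisfies $m(\tau)\le w(0)+C+C\int_0^\tau m$. So $m\lesssim w(0)+1$ on $(0,\tau_0]$. If $|\varphi|\lesssim\vartheta w(-t)$, we split the integral at $|y|=K\sqrt{Mt}$, with $K$ a large constant, to get
$$|\nabla P_t\varphi(0)|\le\int\frac{|y|}{2t}\,\mathsf p_t(y)|\varphi(y)|\,dy\lesssim\sqrt{M/t}\,\big(m(t)+1\big).$$
Differentiating Duhamel's formula with $\tau=\tau_0$ now gives $|\nabla w(0)|\lesssim M(w(0)+1)\lesssim\Lambda(M)$.
\end{proof}

\subsection{Interior estimate}

We measure the regularity of a solution at scale $r$ by
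$$\omega(z,r):=\max_{0<\beta<\gamma}r^\beta\sup_{Q_r(z)}|U|_\beta+r^\gamma\max_{\beta<\gamma}\ \sup_{z'\ne z''\in Q_r(z)}\frac{|U(z')-\Gamma_{z'z''}U(z'')|_\beta}{|z'-z''|^{\gamma-\beta}}.$$
The cylinders in this subsection have radius at most $1$ and lie in $(0,T]\times\R^d$.

\begin{lem}\label{LemSchauder}
If $U$ is a solution near $\overline{Q_r(z)}$ and $\omega(z,r)\le1$, then
$$\omega(z,r/4)\lesssim\osc_{Q_r(z)}u+\omega(z,r)^2+\lambda r^\alpha.$$
\end{lem}

\begin{proof}
Write $z=(t,x)$, and take $s=t-r^2$, $\rho=r$ and $\fK=Q_r(z)$. Then $\|U\|'_\fK\le\omega(z,r)$, so $\|F(U)\|^-_\fK\lesssim m:=\omega(z,r)^2+\lambda r^\alpha$.

Let $\vartheta$ be a cutoff at scale $r$, equal to $1$ on $B_{r/2}(x)$ and supported in $B_{3r/4}(x)$. Its jet has $\|\vartheta\|_{\gamma,0}\lesssim1$. By the product estimate, $H:=\cQ_{<\kappa}(\vartheta F(U))$, extended by $0$, satisfies $\sup_y\|H\|^-_y\lesssim m$. Hence $\|\cP H\|_x\lesssim m$, and $\cP H$ contributes $O(m)$ to $\omega(z,r/4)$.

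On $(s,t]\times B_{r/2}(x)$, the difference $U-\cP H$ takes polynomial values, and its reconstruction $h$ solves $\LL h=0$. So it is the Taylor jet of $h$. Since $\osc h\lesssim\osc u+m$, the interior estimates for the heat equation conclude the proof.
\end{proof}

The next theorem is the main estimate of this work. On the circle, the qualitative fact that the supremum norm controls a H\"older norm is proved in \cite{SS}, by an expansion around the noiseless equation. We follow \cite{MW} in applying a classical estimate to a mollified solution, and we conclude by a doubling argument, as in \cite{PQS}.

\begin{thm}[Interior estimate]\label{ThmInterior}
Set $p:=6/(\alpha\kappa)$. There is $c>0$ with the following property. If $U$ is a solution near $\overline{Q_R(z_0)}$, and $\osc_{Q_R(z_0)}u\le M$ for some $M\ge1$, then
$$\omega(z_0,r_0)\le1\qquad\text{for }r_0:=cR\big(\lambda\Lambda(M)\big)^{-p}.$$
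In particular $|u(z)-u(z_0)|\lesssim(|z-z_0|/r_0)^\alpha$ on $Q_{r_0}(z_0)$.
\end{thm}

\begin{proof}
Let $\delta$ be a small constant, and set $A:=\Lambda(M)/\delta^2$. Implicit constants below do not depend on $\delta$. Choose $c$ so small that $2Ar_0\le R$ and $(\lambda r_0^\alpha)^{\kappa/3}\le\delta A^{-2}$. We claim that, if $r\le r_0$ and $Q_{2Ar}(z)\subset Q_R(z_0)$, then
\begin{equation}\label{EqDoubling}
\omega(z',r)\le\delta\ \text{ for all }z'\in Q_{Ar}(z)\quad\Longrightarrow\quad\omega(z,2r)\le\delta.
\end{equation}
The theorem follows from this claim. Indeed, if $\omega(z_0,r_0)>\delta$, it provides successive points $z_n\in Q_{A2^{-n}r_0}(z_{n-1})$ with $\omega(z_n,2^{-n}r_0)>\delta$. They all lie in $Q_{Ar_0}(z_0)$. This is impossible, since $U$ has a finite $\cD^\gamma$ norm on $Q_R(z_0)$, so that $\omega(z_n,2^{-n}r_0)=O(2^{-n\alpha})$.

We prove \eqref{EqDoubling}. Assume its hypothesis, and set $\mu:=(\lambda r^\alpha)^{1/3}$. Then $A^2\mu^\kappa\le\delta$ and $\mu\le\delta^2$.

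\smallskip
\textbf{Step 1. The expansion is almost polynomial.} Fix a point of $Q_{Ar}(z)$, and write $|\cdot|_{(r)}:=\sum_\beta r^\beta|\cdot|_\beta$. Set
$$U^\circ:=U-u\one-u'\cdot X,\qquad H:=F(U)-g(u)|u'|^2\one.$$
By \eqref{EqSolution}, $|U^\circ|_{(r)}\lesssim r^2|H|_{(r)}$. The noise and the drift contribute $O(\mu^3)$ to $r^2|H|_{(r)}$. The truncation of $g(U)|\partial U|^2$ reduces to $g(u)|u'|^2\one$ when $U^\circ=0$, and $r|\partial U|_{(r)}\lesssim\delta$. So the rest of $H$ contributes $O(\delta|U^\circ|_{(r)})$. For small $\delta$ we obtain
\begin{equation}\label{EqAlmostPolynomial}
|U^\circ|_{(r)}+r^2|H|_{(r)}\lesssim\mu^3.
\end{equation}

\smallskip
\textbf{Step 2. Mollification.} Let $\varphi\ge0$ be a test function with integral $1$, supported in the parabolic ball of radius $1/4$ about $(-1/2,0)$. Set $v(z'):=\langle u,\varphi_{z'}^{\mu r}\rangle$ for $z'\in Q_{Ar}(z)$. By \eqref{EqAlmostPolynomial},
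$$u(z'')=u(z')+u'(z')\cdot(x''-x')+O(\mu^3+\mu^\gamma),\qquad z''\in Q_{\mu r}(z').$$
It follows that $|v-u|\lesssim\mu$ and $r|\nabla v-u'|\lesssim\mu^{\gamma-1}\le\mu^\kappa$.

By Proposition \ref{PropEstimates}(ii) on $Q_r(z')$, the $\cD^\kappa$ seminorm of $F(U)$ on $Q_{r/4}(z')$ is $O(r^{-2-\kappa})$. The degrees in $H$ lie in $(-2,0]$. So \eqref{EqReconstruction} and \eqref{EqAlmostPolynomial} give
$$r^2\big|\LL v-g(u)|u'|^2\big|\lesssim\mu^\kappa+\mu^{-2}\mu^3.$$
Since $r|u'|\le\delta$, we conclude that
$$\big|\LL v-g(v)|\nabla v|^2\big|\le C\mu^\kappa r^{-2}\le(Ar)^{-2}\qquad\text{on }Q_{Ar}(z).$$

\smallskip
\textbf{Step 3. Decay of the oscillation.} The oscillation of $v$ is at most $M$. Apply Lemma \ref{LemGradient}, rescaled, on cylinders of radius $Ar/2$. On $Q_{Ar/2}(z)$ this gives $r|\nabla v|\lesssim\Lambda(M)/A=\delta^2$, and hence $r^2|\LL v|\lesssim\delta^2$. A smooth spatial average of $v$ at scale $r$ therefore has time derivative $O(\delta^2r^{-2})$. Together with the bounds on $\nabla v$ and $v-u$, this gives
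$$\osc_{Q_{8r}(z)}u\lesssim\delta^2.$$
We also have $\omega(z,8r)\lesssim\delta$. Indeed, two points at distance less than $r$ lie in the cylinder $Q_r$ of the later one. For more distant points we use the bounds on the components of $U$ and on the oscillation of $u$. Lemma \ref{LemSchauder} now gives $\omega(z,2r)\le C\delta^2\le\delta$.
\end{proof}

\begin{cor}[Compactness]\label{CorCompact}
Let $Z_n\to Z$ on compact sets, and $\sigma_n\to\sigma$. Let $U_n$ be solutions for $(Z_n,\sigma_n)$ on an open set $O\subset(0,\infty)\times\R^d$, with a fixed cutoff. If the $u_n$ are locally uniformly bounded, a subsequence of $U_n$ converges locally uniformly to a solution for $(Z,\sigma)$.
\end{cor}

\begin{proof}
The statement is local, so we may take the cutoff compactly supported and use a single $\lambda$. Theorem \ref{ThmInterior} bounds the $\cD^\gamma$ norms of the $U_n$ on compact sets, and hence the $\cD^\kappa$ norms of the $F(U_n)$. In particular the $U_n$ are locally bounded and equicontinuous. Any limit point $U$ is locally in $\cD^\gamma$ and satisfies the first identity in \eqref{EqSolution}. The bound \eqref{EqReconstruction} for $\LL u_n$ and $F(U_n)$ passes to the limit, and identifies $\LL u$ with $\cR F(U)$.
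\end{proof}

\section{Global solutions}\label{SecGlobal}

\subsection{The localised equation}

We keep the notation $T,\chi,\lambda$ of Section \ref{SecToolkit}. The proof of \eqref{EqSupBound} below is the argument of \cite{ES}, with the functions $v+n$ in the role of constants.

\begin{prop}\label{PropLocalised}
Let $|\sigma|<1$ and $[v]_1<\infty$. There is a unique solution $u$ on $(s,\infty)\times\R^d$, continuous up to time $s$ with $u(s)=v$, such that $u-v$ is bounded on bounded time intervals. If $\rho\le1$ satisfies $[v]_\rho\le\delta_0$ and $\lambda\rho^\alpha\le\delta_0^2$, then $u$ extends the solution of Proposition \ref{PropLocal}, and
\begin{equation}\label{EqSupBound}
|u(t,x)-v(x)|\le\big\lceil(t-s)/\rho^2\big\rceil,\qquad s\le t\le T.
\end{equation}
Let $\bar u$ correspond to data $(\bar v,\bar\sigma)$ satisfying the same conditions. If $|u-v|$ and $|\bar u-\bar v|$ are at most $M\ge1$ on $[s,T]\times\R^d$, then on this set
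\begin{equation}\label{EqStability}
e^{-|x|}|u-\bar u|\le e^{C(1+Tr^{-2})}\big(\|v-\bar v\|_{*,1}+|\sigma-\bar\sigma|\big),\qquad r:=c\rho\big(\lambda\Lambda(3M)\big)^{-p}.
\end{equation}
\end{prop}

\begin{proof}
Let $u$ be a solution on $[s,T_*)$, with $T_*\le T$, such that $u-v$ is bounded on compact time intervals. We establish three properties.

\smallskip
\textbf{1. The bound \eqref{EqSupBound}.} Set $t_n=s+n\rho^2$, and suppose that $u(t_n)\le v+n$. For small $\eps>0$, let $b$ be the solution of Proposition \ref{PropLocal} with drift $1$, started at time $t_n$ from $v+n+\eps\langle x\rangle$. It stays within $1$ of its initial condition, so $b>u$ for large $|x|$ on compact time intervals. Theorem \ref{ThmComparison} gives $u<b$. Letting $\eps\to0$, we get $u\le v+n+1$ up to time $t_{n+1}$. The lower bound is symmetric.

\smallskip
\textbf{2. Regularity.} Suppose that $|u-v|\le M$. Then $u$ oscillates by at most $3M$ on cylinders of radius $\rho/2$. Theorem \ref{ThmInterior} gives $[u(t)]_r\le\delta_0$ for $t\ge s+\rho^2/2$, with $r$ as in \eqref{EqStability} and $c$ small.

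\smallskip
\textbf{3. Local uniqueness.} Suppose that $[u(t)]_{\rho'}\le\delta_0$ for some $\rho'\le\rho$. By comparison, $u$ lies between the short time solutions started from $u(t)\pm\eps\langle x\rangle$ with drifts $\sigma\pm\eps$. Let $\eps\to0$ and use \eqref{EqLocalStability}. We find that $u$ coincides on $[t,t+\rho'^2]\cap[s,T_*)$ with the short time solution started from $u(t)$.

\smallskip
Taking $t=s$ in the last property and using \eqref{EqLocalHolder}, we see that $[u(t)]_r\le\delta_0$ holds on all of $[s,T_*)$. By \eqref{EqSupBound}, $r$ can be chosen independently of $T_*$. So $u$ is unique, and it can be continued past $T_*$ by restarting close to $T_*$. As $T$ is arbitrary, $u$ is global. Finally, \eqref{EqStability} follows by iterating \eqref{EqLocalStability} at scale $r$.
\end{proof}

\subsection{Extremal solutions}

From now on $L$ is a power of $2$. Let $\chi_L$ be equal to $1$ on $B_L$ and supported in $B_{L+1}$, with $C^2$ norm bounded uniformly in $L$. Let $u_0^L$ be the composition of $u_0$ with the nearest point projection onto $\overline B_L$. We denote by $u_L^\pm$ the solution of Proposition \ref{PropLocalised} with cutoff $\chi_L$, drift $\pm e^{-L}$, and initial condition
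$$u_L^\pm(0,x)=u_0^L(x)\pm\big(e^{-L}+(|x|-L/2)_+\big).$$
Fix $T$. By \eqref{EqTempered}, that proposition applies with parameters $\lambda_L=L^{o(1)}$ and $\rho_L^{-1}=L^{o(1)}$. So
\begin{equation}\label{EqML}
M_L:=1+\max_\pm\sup_{[0,T]\times\R^d}\big|u_L^\pm(t,x)-u_L^\pm(0,x)\big|=L^{o(1)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmMain}(i)]
\textbf{1. Existence.} Take $L$ so large that $M_L<L/4$. Then $u_L^+>u_0+L/4$ and $u_L^-<u_0-L/4$ on $[0,T]\times\partial B_L$. Consider a solution $u$ on $B_L$, with cutoff $1$ and $|\sigma|<e^{-L}$, such that $|u(0)-u_0|<e^{-L}$ and $|u-u_0|\le L/4$ on $[0,T]\times\overline B_L$. Theorem \ref{ThmComparison} gives
\begin{equation}\label{EqSandwich}
u_L^-\le u\le u_L^+\qquad\text{on }[0,T]\times\overline B_L.
\end{equation}
By \eqref{EqML}, this applies to $u=u_{2L}^\pm$ for large $L$. So on each compact set $u_L^+$ eventually decreases and $u_L^-$ eventually increases, to limits $u^+\ge u^-$. By Corollary \ref{CorCompact}, the convergence is locally uniform for $t>0$, and the limits are solutions. They satisfy \eqref{EqSandwich} for all large $L$. This gives the growth bound in the statement. With \eqref{EqLocalHolder}, it also gives
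\begin{equation}\label{EqInitial}
|u^\pm(t,x)-u_0(x)|\le e^{-L}+(t/\rho_L^2)^{\eta/2},\qquad|x|\le L/2,\quad t\le\rho_L^2\wedge T.
\end{equation}
So $u^\pm$ are global solutions.

\smallskip
\textbf{2. Extremality.} Let $u$ be a global solution. In view of \eqref{EqSandwich}, it suffices to prove that $\sup_{[0,T]\times B_L}|u-u_0|=L^{o(1)}$. We know that this quantity is at most $KL^2$, for some $K\ge1$.

Suppose that $\sup_{B_L}|u(s)-u_0|=L^{o(1)}$, as is the case for $s=0$. For $s+\tau\le T$, set $m(L):=\sup_{[s,s+\tau]\times B_L}|u-u_0|$. Given $E,q\ge0$, let $b^\pm$ be the solution with cutoff $\chi_L$ and drift $\pm1/2$, started at time $s$ from
$$u_0^L\pm\big(E+q(|x|-L/2)_+\big).$$
Here \eqref{EqSupBound} applies with $\rho^{-2}\le L^{o(1)}+Cq^2$. So we can choose $E=L^{o(1)}$, independent of $q$ and larger than $\sup_{B_L}|u(s)-u_0|$, such that $b^\pm$ moves by at most $E+C\tau q^2$ on $[s,s+\tau]$.

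Take $q=4(m(L)+1)/L\le8KL$ and $\tau\le1/(256CK)$. Then $C\tau q^2\le(m(L)+1)/8$, while $qL/2=2(m(L)+1)$. Hence $b^-<u<b^+$ on the parabolic boundary of $[s,s+\tau]\times B_L$. By comparison,
$$m(L/2)\le L^{o(1)}+m(L)/8.$$
Since $8^{-j}m(2^jL)\to0$, iteration gives $m(L)=L^{o(1)}$. Finitely many time steps cover $[0,T]$.
\end{proof}

By Remark \ref{RemClassical}, the same proof has the following consequence for the canonical or BPHZ model of a smooth noise. Every classical solution started from $u_0$, with at most quadratic growth, lies between $u^-$ and $u^+$.

\subsection{Uniqueness and continuity}

\begin{lem}\label{LemCriterion}
If $D(3M_L)=o(\log L)$, then $u^-=u^+$ on $[0,T]\times\R^d$.
\end{lem}

\begin{proof}
Apply \eqref{EqStability} to $u_L^+$ and $u_L^-$. The hypothesis and \eqref{EqML} give $\Lambda(3M_L)=L^{o(1)}$, so $r^{-2}=L^{o(1)}$. The data differ by $O(e^{-L/2})$ in the norm of \eqref{EqStability}. Hence
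$$0\le(u^+-u^-)(t,x)\le\exp\big(|x|+L^{o(1)}-L/2\big)\longrightarrow0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}(ii) and (iii)]
Under \eqref{EqShallow}, we have $D(3M_L)\lesssim\log(3M_L)=o(\log L)$ by \eqref{EqML}. If the quantities in \eqref{EqTempered} are bounded, so is $M_L$. In both cases Lemma \ref{LemCriterion} applies for every $T$.

In (iii), the bounds \eqref{EqML} and \eqref{EqInitial} are uniform in $n$. By Corollary \ref{CorCompact}, every subsequence of $u_n^\pm$ has a further subsequence that converges, locally uniformly on $[0,\infty)\times\R^d$, to a global solution for $(Z,u_0)$. The only such solution is $u$.
\end{proof}

\subsection{Random noise}

Let $\zeta$ be renormalisable. Every sequence of $\eps$'s tending to $0$ has a subsequence with $\sum_n\mathbb E\|Z_{\eps_n};Z\|^k_\fK<\infty$ for all $k$ and all compact $\fK$. By stationarity, almost surely
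$$\sum_{y\in\Z^d}\langle y\rangle^{-d-1}\Big(\|Z\|^k_{\fK+y}+\sum_n\|Z_{\eps_n};Z\|^k_{\fK+y}\Big)<\infty.$$
So $Z$ and each $Z_\eps$ are almost surely tempered. Along the subsequence, the models converge almost surely and are uniformly tempered. The convergence in Theorem \ref{ThmRandom} therefore follows from Theorem \ref{ThmMain}(iii) once we know that $u^-=u^+$.

Under \eqref{EqShallow} this is Theorem \ref{ThmMain}(ii). Otherwise we use Lemma \ref{LemCriterion}, the bound $D(M)\le\|g\|_\infty M$, and the next statement. Its proof counts time steps adapted to the noise, in the spirit of \cite{CLL}.

\begin{prop}
If $\zeta$ is white in time and \eqref{EqData} holds, then almost surely $M_L=o(\log L)$ for every $T$.
\end{prop}

\begin{proof}
Fix an integer $T$ and $\eps>0$. Let $u$ be $u_L^+$ or $u_L^-$. With $K:=K_\eps+1$, the function $\psi(x):=\inf_y\{u(0,y)+K|x-y|\}$ is deterministic and $K$-Lipschitz. By \eqref{EqData},
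$$|u(0)-\psi|<h:=\lfloor K+\eps\log L\rfloor+1.$$

Fix $y\in\Z^d$ and a power of two $R$. Set $\phi(x):=(|x-y|-R/2)_+$. Given a dyadic interval $I\subset[0,T]$, consider the solutions with cutoff $\chi_L\,\chi_R(\cdot-y)$ and drift $\pm1/2$, started at the left end of $I$ from $\psi\pm\phi+a$, for $a\in\Z$. Call $I$ \emph{good} if all of them stay within $1$ of their initial conditions on $I\times\R^d$, and \emph{bad} otherwise.

Partition $[0,T]$ into $n_0\le2T\sqrt R$ equal dyadic intervals of length at most $R^{-1/2}$. Then bisect bad intervals until none is left. Let $N(y,R)$ be the final number of intervals.

\smallskip
\textbf{1. Independence.} For a smooth BPHZ model, the solutions above solve a classical equation whose only random coefficient is the mollified noise. By Remark \ref{RemClassical} and the uniqueness argument of Proposition \ref{PropLocalised}, they are determined on $I$ by the mollified noise on $I$. They converge in probability to the solutions for $Z$, by \eqref{EqLocalHolder}, \eqref{EqSupBound}, Corollary \ref{CorCompact} and uniqueness. So, up to a null set, the event that $I$ is bad depends only on $\zeta$ in an arbitrary neighbourhood of $I$. These events are independent for intervals at positive distance from each other.

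\smallskip
\textbf{2. The number of steps.} We claim that for every $q$, and for $R$ large uniformly in $y$ and $L$,
\begin{equation}\label{EqTail}
\mathbb P\big(N(y,R)>R/32\big)\le e^{-qR}.
\end{equation}
Let $\lambda$ be $1$ plus the supremum of $\|Z\|_z$ on $[0,T]\times B_{R+1}(y)$. Each moment of $\lambda$ is $O(R^d)$. For large $R$, Proposition \ref{PropLocal} shows that $I$ is good as soon as $\lambda|I|^{\alpha/2}\le\delta_0^2$. Fix $k>2d$. For large $R$, an interval $I$ of generation $j\ge0$ is thus bad with probability at most
$$C_kR^d|I|^k\le2^{-k(j+1)}.$$

If at least $n$ bisections occur, there is a family of exactly $n$ bad intervals that is closed under taking ancestors. There are at most $2^{n_0+2n}$ candidate families, since one is specified by a yes or no answer for each initial interval and each child of a member. The minimal intervals of such a family have disjoint interiors, and the sum of their weights $j+1$ is at least $n$. Keeping every other one, we obtain intervals at positive distance from each other, with total weight at least $n/2$. So at least $n$ bisections occur with probability at most $2^{n_0+2n-kn/2}$. We take $n=R/64\ge n_0$ and $k$ large to get \eqref{EqTail}.

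\smallskip
\textbf{3. Descent through the scales.} Set $m(R):=\sup_{[0,T]\times B_R(y)}|u-\psi|$. Suppose that
$$m(R)\le R/4,\qquad N(y,R)\le R/32,\qquad R\ge16h.$$
Number the good intervals $i=0,1,\dots$ from left to right. On the $i$-th one, compare $u$ in $B_R(y)$ with the solutions started from $\psi\pm(\phi+h+2i)$. They enclose $u$ strictly on $\partial B_R(y)$, where $\phi=R/2$. By induction, $|u-\psi|\le\phi+h+2i+1$ on that interval. Hence
$$m(R/2)\le h+2N(y,R)\le R/8.$$
The inequality $m(R)\le R/4$ holds for large $R$, because $u-\psi$ is bounded. Let $R_L$ be the smallest power of two that is at least $16h$. If $N(y,R)\le R/32$ for all $y$ and all $R\ge R_L$, we can descend to $m(R_L)\le R_L/4\le8h$. For large $L$ the balls $B_{R_L}(y)$ cover $\R^d$, so $|u-u(0)|\le9h$ on $[0,T]\times\R^d$.

If $|y|>L+R+2$ the cutoff vanishes, and all intervals are good for large $R$. By \eqref{EqTail}, the above condition on $N$ thus fails with probability at most $C\sum_{R\ge R_L}(L+R)^de^{-qR}$. Since $R_L\ge16\eps\log L$, this is at most $1/L$ for $q$ and $L$ large. The Borel--Cantelli lemma gives $\limsup M_L/\log L\le9\eps$ almost surely, and $\eps$ is arbitrary.
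\end{proof}

This completes the proof of Theorem \ref{ThmRandom}.

\section{Non-uniqueness}\label{SecCounter}

We prove Theorem \ref{ThmCounter}. We build a solution with a steep front at each integer, and place on each front a small oscillation of the noise that makes it unstable. The rates of instability grow so fast that a perturbation crosses infinitely many fronts in finite time.

\subsection{A solution with steep fronts}

Take $G(0)=0$. The sign condition on $g$ gives $G\ge0$ and $D(M)\le\min\{G(2M),G(-2M)\}$. So $G(u)/\log|u|\to\infty$ as $|u|\to\infty$. Set $\Phi(u):=\int_0^ue^G$ and $\phi:=\Phi'\circ\Phi^{-1}$. For $w=\Phi(u)$, the classical equation with drift $\sigma$ reads
\begin{equation}\label{EqW}
\LL w=\phi(w)(\zeta+\sigma).
\end{equation}
The function $\phi\ge1$ tends to infinity at both ends, and $\phi',\phi''$ are bounded. Moreover
\begin{equation}\label{EqPhi}
|w|/\phi(w)\le|\Phi^{-1}(w)|=|w|^{o(1)}.
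\end{equation}

The function $\phi'(s)$ is not a linear combination of $1,s,\phi(s),s\phi(s)$. Indeed, such a combination is bounded only if it is constant, and $\phi$ is not affine. So there is $\psi\in C_c^\infty(\R)$, orthogonal to these four functions, with $\int\phi'\psi=1$. The orthogonality allows us to write
$$\psi=-y'',\qquad\phi\psi=-k'',\qquad y,k\in C_c^\infty(\R).$$

Fix a large $n_0$. For $n\in\Z$, set
$$\nu_n:=(n_0+|n|)^3,\qquad A_n:=\nu_n^{1/(1-\alpha)},\qquad s_n(x):=(-1)^nA_n(x-n).$$
Let $J_n\subset[n-1/8,n+1/8]$ be an interval of length $O(1/A_n)$ that contains the supports of $y(s_n)$ and $k(s_n)$. Choose the following smooth functions.
\begin{itemize}
\item $S$ is $2$-periodic, vanishes only on $\Z$, and equals $(-1)^n(x-n)$ for $|x-n|\le1/4$.
\item $a\ge0$ has bounded derivatives, and equals $\log A_n$ for $|x-n|\le1/4$.
\item $\theta$ is nondecreasing, equals $0$ for $t\le0$, and equals $1$ for $t\ge1$.
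\end{itemize}
Define
$$W:=e^{\theta(t)a(x)}S(x),\qquad\bar w:=W+\theta(t-1)\sum_nA_n^{-\alpha}k(s_n),\qquad\zeta:=\frac{\LL\bar w}{\phi(\bar w)}.$$
Then $\bar u:=\Phi^{-1}(\bar w)$ is a smooth solution of \eqref{EqMain}, with periodic initial condition $u_0=\Phi^{-1}(S)$. By \eqref{EqPhi}, $|\bar u|\le\langle x\rangle^{o(1)}$.

Since $S''$ and $a'$ vanish near the zeros of $S$, we have $|\LL W|\lesssim(1+a)|W|$. So \eqref{EqPhi} gives $|\zeta|\le\langle x\rangle^{o(1)}$ if $t\le1$ or $x\notin\bigcup J_n$. For $t\ge1$ and $|x-n|\le1/4$ we have $W=s_n$, and therefore
\begin{equation}\label{EqZeta}
\zeta=\theta(t-1)A_n^{2-\alpha}\psi(s_n)+O(A_n^{2-2\alpha})\one_{J_n}.
\end{equation}

\subsection{The enhanced noise}

\begin{lem}
The canonical model of $\zeta$ is tempered.
\end{lem}

\begin{proof}
We work near a point $z=(t,x)$, at scales $r\le1$, and allow constants of size $\langle x\rangle^{o(1)}$. The $A_n$ that matter are comparable to a single number $A$. Set $Y:=\theta(t-1)\sum_nA_n^{-\alpha}y(s_n)$. It is bounded in the parabolic H\"older space $\mathcal C^\alpha$. By \eqref{EqZeta}, $\zeta=\LL Y+\xi$, with
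$$|\xi|+|\partial_xY|^2+|Y\LL Y|\lesssim1+\sum_nA_n^{2-2\alpha}\one_{J_n}.$$
As $0<2-2\alpha<1$, the average of the right hand side at scale $r$ is at most a multiple of $1+A^{2-2\alpha}\min(1,(Ar)^{-1})\lesssim r^{2\alpha-2}$. So $\xi\in\mathcal C^{2\alpha-2}$ and $\zeta\in\mathcal C^{\alpha-2}$. Moreover $\mathsf K*\zeta=Y+Y^\sharp$ with $Y^\sharp\in\mathcal C^{2\alpha}$, where $\mathsf K$ is the truncated heat kernel. In particular $\partial_xY^\sharp$ is bounded.

By Appendix \ref{AppModels}, it suffices to bound the symbols of negative degree. For $\alpha>2/3$ these are
$$\Xi,\qquad X\Xi,\qquad\partial\cI\Xi,\qquad(\partial\cI\Xi)^2,\qquad\Xi\,\cI\Xi.$$
The first four are controlled by the bounds above. The last is represented by
$$\xi\,\big(\mathsf K*\zeta-(\mathsf K*\zeta)(z)\big)+Y\LL Y-Y(z)\LL Y+\big(Y^\sharp-Y^\sharp(z)\big)\LL Y.$$
Test this at scale $r$. The first two terms are $O(r^{2\alpha-2})$. The third is at most a multiple of $A^{-2\alpha}\min(A^2,r^{-2})\le r^{2\alpha-2}$. The fourth is a Young product, since $3\alpha>2$, and is $O(r^{\alpha-1})$.
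\end{proof}

\subsection{The instability}

We know that $u^-\le\bar u\le u^+$. It remains to prove that $u^+\ne\bar u$.

\begin{proof}[Proof of Theorem \ref{ThmCounter}]
\textbf{1. A lower bound to start from.} For large $L$, the function $v:=\Phi(u_L^+)-\bar w$ is nonnegative on $[0,3]\times[-L,L]$. It is at least $e^{-L}$ on the parabolic boundary. By \eqref{EqW},
\begin{equation}\label{EqV}
\LL v\ge\big(\phi(\bar w+v)-\phi(\bar w)\big)\zeta+e^{-L}\ge-CA_L^2v+e^{-L}.
\end{equation}
The maximum principle gives $v\ge e^{-2L}$ for large $L$.

\smallskip
\textbf{2. Unstable modes.} For $t\ge2$, the functions $\bar w$ and $\zeta$ do not depend on time. Set $V:=\phi'(\bar w)\zeta-c_0\|\phi''\|_\infty|\zeta|$, so that
\begin{equation}\label{EqLinearLower}
\big(\phi(\bar w+b)-\phi(\bar w)\big)\zeta\ge Vb,\qquad0\le b\le c_0.
\end{equation}
Take $c_0$ small and $n_0$ large. By \eqref{EqZeta} and $\int\phi'\psi=1$,
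$$\int_{J_n}V\ge\frac{\nu_n}2,\qquad\int_{n-1/2}^{n+1/2}|V|\lesssim\nu_n,\qquad V=0\ \text{ on }[n-\tfrac14,n+\tfrac14]\setminus J_n.$$
For $n\ge1$, let $e_n$ be the largest Dirichlet eigenvalue of $\partial_x^2+V$ on $I_n:=(-n-\frac12,n+\frac12)$. Let $E_n>0$ be its eigenfunction, with maximum $1$.

Test the Rayleigh quotient with the trapezoid that equals $1$ on $J_n$ and has ramps of length $8/\nu_n$. This gives $e_n\gtrsim\nu_n^2$. The inequality $\sup\varphi^2\le\|\varphi\|_2^2+2\|\varphi\|_2\|\varphi'\|_2$ on unit intervals gives $e_n\lesssim\nu_n^2$.

Let $J\subset I_n$ be an interval of length $c/\nu_n$, with $c$ small. Then $|J|\int_J|e_n-V|\le1/100$. So $E_n$ differs on $J$ from an affine function by at most $\frac1{100}\sup_JE_n$. Being positive, it is at least $\frac15\sup_JE_n$ on the middle half of $J$. Chaining such intervals from the maximum point, we find $C_1\ge1$ such that
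\begin{equation}\label{EqHarnack}
E_{n+1}\ge e^{-C_1n\nu_n}\quad\text{on }I_n,\qquad n\ge1.
\end{equation}

\smallskip
\textbf{3. Propagation.} Set $\tau_n:=C_1n\nu_n/e_n\lesssim n^{-2}$. Fix $n_1\ge1$ with $\sum_{n>n_1}\tau_n\le1$. Suppose that $n_1<n<L$, that $2\le t_0\le3-\tau_n$, and that
\begin{equation}\label{EqCascade}
v(t_0,\cdot)\ge c_0e^{-C_1n\nu_n}\qquad\text{on }I_n.
\end{equation}
The function $c_0e^{-C_1n\nu_n+e_n(t-t_0)}E_n$ vanishes on $\partial I_n$, and is at most $c_0$ up to time $t_0+\tau_n$. By \eqref{EqV}, \eqref{EqLinearLower} and the classical comparison principle, it stays below $v$. So $v(t_0+\tau_n,\cdot)\ge c_0E_n$. By \eqref{EqHarnack}, the bound \eqref{EqCascade} then holds for $n-1$ at time $t_0+\tau_n$.

By the first step, \eqref{EqCascade} holds for $n=L-1$ and $t_0=2$, when $L$ is large. Descending to $n_1$, we obtain
$$\max_{2\le t\le3}\big(\Phi(u_L^+)-\bar w\big)(t,0)\ge c_0e^{-C_1n_1\nu_{n_1}}.$$
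The right hand side does not depend on $L$, and $u_L^+\to u^+$ locally uniformly for $t>0$. So $u^+\ne\bar u$.
\end{proof}

\appendix

\section{Details on the regularity structure}\label{Appendix}

\subsection{Models and reconstruction}\label{AppModels}

The structure is built as in \cite[Section 8]{H} and \cite{BHZ}. It contains the polynomials and a noise symbol $\Xi$ of degree $\alpha-2$. The integration map $\cI$ raises degrees by $2$ and vanishes on polynomials. The abstract gradient $\partial$ lowers degrees by $1$. One keeps the products that appear in $f(U)\Xi+g(U)|\partial U|^2$, up to a fixed sufficiently large degree. Since $\alpha$ is irrational, only polynomials have integer degree.

We write $|\cdot|_\beta$ for the norm of the component of degree $\beta$, and $\cQ_{<a}$ for the projection on degrees less than $a$. The number $\kappa$ is smaller than every positive degree. The unknown $U$ takes values in the span of $\one$, $X=(X_1,\dots,X_d)$ and the $\cI\tau$ of degree less than $\gamma$. The lowest positive degree there is $\alpha$. Smooth functions are identified with their Taylor jets, and $f(U):=\cQ_{<\gamma}\sum_jf^{(j)}(u)(U-u\one)^j/j!$.

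The heat kernel is the sum of a compactly supported kernel $\mathsf K$ that annihilates polynomials of low degree, and a smooth remainder. Both vanish for negative times. A model is admissible if it acts in the usual way on polynomials, realises $\mathsf K$ for $\cI$, and intertwines $\partial$ with $\nabla$. The norm $\|Z\|_\fK$ and the distance $\|Z;\bar Z\|_\fK$ are those of \cite[Section 2.3]{H}. The norm of an admissible model is bounded by a polynomial in the bounds for $\Pi$ on symbols of negative degree, taken on a slightly larger set. This follows from \cite[Proposition 3.31 and Theorem 5.14]{H}, as in the proof of \cite[Theorem 10.7]{H}.

Let $\varphi_z^r$ be the $L^1$-preserving parabolic rescaling of a test function, centred at $z$. For $H\in\cD^\kappa$, the reconstruction $\cR H$ is the unique distribution such that, locally uniformly,
\begin{equation}\label{EqReconstruction}
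\big|\langle\cR H-\Pi_zH(z),\varphi_z^r\rangle\big|\lesssim r^\kappa\sup_{z',z'',\beta}\frac{|H(z')-\Gamma_{z'z''}H(z'')|_\beta}{|z'-z''|^{\kappa-\beta}}.
\end{equation}
The supremum can be restricted to the ball of radius $2r$ about $z$ \cite[Theorem 3.10 and Lemma 6.7]{H}. If $\varphi$ is supported in the ball of radius $1/4$ about $(-1/2,0)$, it can be restricted to $Q_r(z)$. To see this, apply the bound at $z+(-r^2/2,0)$ and change the base point.

\subsection{Continuity results}\label{AppEstimates}

We use the following facts about the spaces $\cD^{a,b}$ with norm $\|\cdot\|_{a,b}$. A lower index denotes the lowest degree of the sector. Constants are uniform over models of bounded norm.
\begin{itemize}
\item The product is a bounded bilinear map $\cD^{a_1,b_1}_{r_1}\times\cD^{a_2,b_2}_{r_2}\to\cD^{a,b}_{r_1+r_2}$, with $a=(a_1+r_2)\wedge(a_2+r_1)$ and $b=(b_1+r_2)\wedge(b_2+r_1)\wedge(b_1+b_2)$ \cite[Proposition 6.12]{H}.
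\item Composition with a smooth function is bounded and Lipschitz on bounded subsets of $\cD_0^{\gamma,0}$ \cite[Proposition 6.13]{H}. The gradient maps $\cD^{\gamma,\eta}$ to $\cD^{\gamma-1,\eta-1}$ \cite[Proposition 6.15]{H}.
\item On a strip of height $\rho^2$, the operator $\cP$ maps $\cD_{\alpha-2}^{\kappa,2\eta-2}$ to $\cD^{\gamma,\eta}$ with norm $O(\rho^\eta)$. The difference $\cP H-\cQ_{<\gamma}\cI H$ is polynomial. The function $\cR\cP H$ is continuous, vanishes at time $s$, and satisfies $\LL\cR\cP H=\cR H$ \cite[Proposition 6.16, Theorem 7.1 and Lemma 7.3]{H}. These estimates are local: the part due to a compactly supported kernel involves $H$ and the model only within the range of that kernel.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{PropEstimates}]
(i) If $|z-z'|\le\ell_z\wedge\ell_{z'}$, the bound follows from the component of degree $0$ of $U(z)-\Gamma_{zz'}U(z')$, since the positive degrees in $U$ exceed $\eta$. Otherwise, join both points to time $s+|z-z'|^2$ along dyadic times, and sum a geometric series.

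(ii) The norms involve only pairs of points at distance at most $\rho$. For such a pair $z,z'$, subtract the constant $u(z)$ from $U$ and $V$, and translate $f$ and $g$ accordingly. This does not change the bounds on their derivatives. By (i) and the composition estimate,
$$\|f(U)\|_{\gamma,0}\lesssim1,\qquad\|f(U)-f(V)\|_{\gamma,0}\lesssim\|U-V\|_\fK,$$
and likewise for $g$. When $\|U-V\|_\fK>1$, the second bound follows from the first.

Hence $\|\chi f(U)\Xi\|_{\kappa,\alpha-2}\lesssim1$, which gives $\|\chi f(U)\Xi\|^-_\fK\lesssim\rho^\alpha$. Next, $\|\partial U\|_{\gamma-1,\eta-1}\lesssim\rho^{-\eta}\|U\|'_\fK$, since $\partial\one=0$. The product estimate gives
$$\|g(U)\,\partial U\cdot\partial V\|^-_\fK\lesssim\|g(U)\|_{\gamma,0}\,\|U\|'_\fK\|V\|'_\fK.$$
Finally $\|\one\|^-_\fK\le\rho^2$. This proves the first bound, and the second follows by multilinearity.

(iii) The part of $\|\cP H\|'_x$ due to $\mathsf K$ is bounded by $\|H\|^-_y$ for $y$ at bounded distance from $x$. Split the smooth remainder of the heat kernel by a partition of unity on unit cubes. For bounded times, the $C^j$ norms of the pieces have Gaussian decay. Summing their contributions gives the bound on $\|\cP H\|'_x$. The bound on $\sup|\cR\cP H|$ follows from (i), because this function vanishes at time $s$.
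\end{proof}

\subsection{Smooth models}\label{AppSmooth}

For a smooth model, $\cR F(U)(z)=(\Pi_zF(U)(z))(z)$ is locally H\"older continuous. So a solution $u$ is of class $C^{1,2}$. For the canonical model, this expression is the classical right hand side. For the BPHZ model $Z_\eps$, the first identity in \eqref{EqSolution} implies, by \cite{BCCH}, that
$$\cR F(U)=\chi f(u)\zeta_\eps+g(u)|\nabla u|^2+\sigma+\sum_\tau c_\eps(\tau)\Upsilon_\tau(x,u,\nabla u).$$
The sum is finite and the $c_\eps(\tau)$ are deterministic. The $\Upsilon_\tau$ are polynomials in $\nabla u$ and in the derivatives of $\chi,f,g$, and they do not depend on $\sigma$. The dependence on $x$ fits the setting of \cite{BCCH} after adjoining the equations $\LL x_j=0$. Where $\chi=1$ and $\sigma=0$, this is \eqref{EqRenormalised}.

\begin{thebibliography}{99}

\bibitem{BB} I. Bailleul and F. Bernicot, High order paracontrolled calculus. \emph{Forum Math. Sigma} 7 (2019), e44. arXiv:1609.06966.

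\bibitem{BH} I. Bailleul and M. Hoshino, Paracontrolled calculus and regularity structures I. \emph{J. Math. Soc. Japan} 73 (2021); II, \emph{J. \'Ec. polytech. Math.} 8 (2021).

\bibitem{BM} I. Bailleul and N. Moench, Local expansion properties of paracontrolled systems. arXiv:2412.12670.

\bibitem{BCCH} Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer, Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{BHZ} Y. Bruned, M. Hairer and L. Zambotti, Algebraic renormalisation of regularity structures. \emph{Invent. Math.} 215 (2019).

\bibitem{BrM} Y. Bruned and N. Moench, A general paracontrolled ansatz for singular SPDEs. arXiv:2608.09700.

\bibitem{CLL} T. Cass, C. Litterer and T. Lyons, Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013).

\bibitem{CFW} A. Chandra, G. de Lima Feltes and H. Weber, A priori bounds for 2-d generalised parabolic Anderson model. arXiv:2402.05544.

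\bibitem{CH} A. Chandra and M. Hairer, An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{ES} S. Esquivel and F. Schwarzfischer, A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem{GIP} M. Gubinelli, P. Imkeller and N. Perkowski, Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3 (2015), e6.

\bibitem{H} M. Hairer, A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem{HL} M. Hairer and C. Labb\'e, Multiplicative stochastic heat equations on the whole space. \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem{HS} M. Hairer and R. Steele, The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

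\bibitem{MW} A. Moinat and H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{PR} N. Perkowski and T. C. Rosati, The KPZ equation on the real line. \emph{Electron. J. Probab.} 24 (2019).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems I. \emph{Duke Math. J.} 139 (2007).

\bibitem{SS} J. Sauer and R. Steele, Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

\bibitem{SZZ1} H. Shen, R. Zhu and X. Zhu, Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus. arXiv:2402.19137.

\bibitem{SZZ2} H. Shen, R. Zhu and X. Zhu, Global well-posedness for generalized parabolic Anderson model on the whole plane. arXiv:2606.26681.

\bibitem{ZZZ} X. Zhang, R. Zhu and X. Zhu, Singular HJB equations with applications to KPZ on the real line. \emph{Probab. Theory Related Fields} 183 (2022).

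\end{thebibliography}

\end{document}
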